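\documentclass[11pt,onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbb{I}}

\begin{document}
\title{Reliable Random Access without a Common Clock}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a slotted collision channel to which users arrive as a Poisson
process of rate $\lambda$. Each user has one packet, has no identity or
global clock, and learns only whether its own transmissions succeed. The
classic results for this model are negative, and it has been asked what
minimal further assumption makes constant throughput possible. We show
that it suffices to allow an arbitrarily small fraction of the packets to
be dropped. For every $\lambda<1/(2e)$ and every small $\epsilon>0$, we
construct a policy that, from any initial backlog, delivers all but a
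fraction $\epsilon$ of the packets in the long run. A packet stays for
$O(\log^9(1/\epsilon))$ slots and is transmitted at most three times on
average. The policy divides time into interleaved subsequences without
any pre-agreement, and a user changes its offset after each collision.
The offsets are nested so that a congested group of subsequences shrinks
from both ends. We also show that every backoff protocol that never drops
packets has throughput zero almost surely, at every positive arrival
rate. This extends Aldous's theorem on binary exponential backoff to all
backoff protocols, and strengthens the recent result of Goldberg and
Lapinskas that none of them is positive recurrent.
\end{abstract}

\begin{IEEEkeywords}
Random access, contention resolution, acknowledgement-based protocols,
time division, backoff, throughput.
\end{IEEEkeywords}

\section{Introduction}

\subsection{Random Access with Acknowledgement Feedback}
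In the classic infinite-population model of random access, users arrive
at a shared channel at rate $\lambda$ per slot, each with one packet. A
transmission succeeds if it is the only one in its slot. A policy is
\emph{acknowledgement-based} if a user observes nothing except the
outcomes of its own transmissions. Slotted ALOHA and exponential backoff
are the standard examples.

The difficulty is that congestion sustains itself. Collisions cause
retransmissions, which cause more collisions, and a new user cannot tell
that it should wait. Kelly~\cite{Kelly} asked in 1985 whether any
acknowledgement-based policy is stable at a positive rate.
Aldous~\cite{Aldous} showed that the throughput of binary exponential
backoff is zero for every $\lambda>0$, and expected his argument to
extend to every backoff protocol. If users share a global clock, on the
other hand, every rate below $1/e$ can be sustained~\cite{GMPS}.

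\subsection{Reliable Access without a Common Clock}
In view of the negative results, Cai \emph{et al.}\
\cite[Question~1.1]{Cai} asked for the minimal additional assumptions
under which an acknowledgement-based policy can achieve constant
throughput. They study the addition of a global clock.

We consider Poisson arrivals and give the users no additional
information. We only relax the requirement of delivery, as is customary
in information theory. A rate is \emph{reliably achievable} if the
fraction of lost packets can be made arbitrarily small while the rate
stays fixed. The problem is whether any positive rate is reliably
achievable.

A retry limit does not by itself solve this problem. A loss of $\epsilon$
requires a limit of $k=\Omega(\log(1/\epsilon))$ attempts. During
congestion, users make all their attempts, and the channel carries
$k\lambda$ transmissions per slot. Keeping this load bounded forces
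$\lambda=O(1/\log(1/\epsilon))$. At a fixed rate, the policy must
therefore recover from arbitrarily heavy congestion of its own making,
although its users cannot agree on a moment at which to pause.

\subsection{Main Results}
We show that every rate below $1/(2e)$ is reliably achievable. This is
half of the rate obtained in~\cite{GMPS} with a global clock. The retry
limit of our policy has the optimal order $\log(1/\epsilon)$, its delay
is polylogarithmic in $1/\epsilon$, and its mean number of transmissions
is bounded by an absolute constant.

The policy builds on the time division structure that Liu and
Zhao~\cite{LZ} introduced for decentralized multi-armed bandits. Their
players divide time into interleaved subsequences, hold private offsets,
and redraw an offset after a collision. No pre-agreement is needed,
because a change of offset can be carried out with a local clock. Their
players are permanent and eventually become orthogonal. Our users are
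transient, and we use the changes of offset for a different purpose: to
let uncongested subsequences clear their congested neighbors.

We also settle the throughput of backoff protocols without a retry limit.
For every such protocol and every $\lambda>0$, the fraction of slots that
contain a collision tends to one almost surely.

We do not determine the largest reliably achievable rate. Nor do we treat
policies that never drop packets outside the backoff class, so Kelly's
question in its lossless form is beyond the scope of this paper.

\subsection{Applications}
The model describes a large population of simple devices, such as sensors
that wake up, send one report, and switch off. Such a device may be
unable to monitor the channel or track a beacon. Our result shows that
neither ability is needed in principle for highly reliable delivery at a
constant load. The construction is asymptotic. Its constants and its
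guaranteed recovery time are far too large for direct use.

\subsection{Related Work}
Kelly and MacPhee~\cite{KM} showed that protocols that back off more
slowly than exponentially deliver only finitely many packets. Goldberg,
Jerrum, Kannan and Paterson~\cite{GJKP} ruled out stability above rate
$0.42$ for backoff protocols, and above $0.531$ for all
acknowledgement-based policies. Goldberg and Lapinskas proved that
backoff protocols are not positive recurrent at any positive rate, first
outside an exceptional class~\cite{GL1} and then in general~\cite{GL2}.
Failure of positive recurrence does not bound the throughput, since the
backlog may grow sublinearly. Theorem~\ref{thm:backoff} shows that the
backlog grows at the full arrival rate, and so implies the theorem
of~\cite{GL2}. Its proof uses the externally jammed channel
of~\cite{Aldous} and the idea in~\cite{GL2} that users with long waits
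form a reservoir of interference. The new step is a descent on the
jamming probability.

The known positive results use resources that are absent here. Tree
algorithms~\cite{Cap} require users to listen to the channel, and the
infinite-population protocol of~\cite{GMPS} requires a global clock. The
protocol sequences of Massey and Mathys~\cite{MM} need no
synchronization, but they serve a fixed set of users that code across
many packets. To our knowledge, no positive rate was known to be reliably
achievable in the present model.

The principle that a local rule can protect one phase by eroding finite
regions of another is due to Toom~\cite{Toom}. A front that advances from
a lightly loaded region also appears in spatially coupled random
access~\cite{Liva}, where it relies on a designed boundary and on
interference cancellation. Here the spatial dimension is created by time
division, and the front starts from a chance gap in the arrivals. Our
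separation of normal from singular portions of time follows the analysis
in~\cite[Appendix~F]{LZ}.

\subsection{Notations}
Slots are indexed by integers, and all intervals of time are intervals of
integers. We write $\ind\{\cdot\}$ for an indicator and use natural
logarithms. Throughout, $p=1-1/e$.

\section{Classic Results on Backoff Protocols}\label{sec:classic}
A \emph{backoff protocol} is given by numbers $q_0,q_1,\ldots\in(0,1]$. A
user is in \emph{state} $j$ if it has failed $j$ times. In that state it
transmits in each slot independently with probability $q_j$. It never
gives up. Binary exponential backoff has $q_j=2^{-j}$.

{\em Theorem~\cite{Aldous,GL2}:} Let $\lambda>0$. Under binary
exponential backoff, the long-run rate of successful transmissions is
zero. Under any backoff protocol, the expected return time to the empty
state is infinite.

We do not use this theorem. The only outside results that we need are the
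standard ones listed in Appendix~A and the ergodic theorem.

\section{Problem Formulation}
The numbers of users arriving in slots $1,2,\ldots$ are independent
Poisson variables with mean $\lambda$. To model an initial backlog, we
allow an arbitrary fixed finite set of arrivals in slots $t\le0$. A user
that transmits alone in a slot succeeds and leaves. If several users
transmit, they all fail.

Until it leaves, a user observes only its own failures, so it can draw
all its transmission times in advance. A \emph{policy} $\pi$ is thus a
probability law on nonempty, finite or infinite, sequences
$0\le s_1<s_2<\cdots$ of integers. A user arriving in slot $t$ draws such
a sequence independently of everything else. Its $j$th attempt is
\emph{scheduled} for slot $t+s_j$, and is made if the earlier attempts
have failed. The user is \emph{dropped} if its last attempt fails. The
law $\pi$ does not depend on $t$, which expresses the absence of a common
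clock.

The policy has \emph{deadline} $D$ if $s_j<D$ for all $j$. For such a
policy, define the loss and the mean number of transmissions by
\begin{align*}
\ell(\pi)&=\frac1\lambda\limsup_{t\to\infty}
\E[\text{number of users dropped in slot }t],\\
\nu(\pi)&=\frac1\lambda\limsup_{t\to\infty}
\E[\text{number of transmissions in slot }t].
\end{align*}
Every user succeeds or is dropped within $D$ slots. The long-run expected
throughput is therefore at least $\lambda(1-\ell(\pi))$.

\begin{definition}
A rate $\lambda>0$ is \emph{reliably achievable} if, for every
$\epsilon>0$, some policy with a finite deadline has
$\ell(\pi)\le\epsilon$.
\end{definition}

\section{A Positive Reliably Achievable Rate}
\begin{theorem}\label{thm:main}
Every $\lambda\in(0,1/(2e))$ is reliably achievable. More precisely, for
every $\epsilon\in(0,1/2)$ there is a policy $\pi$ with at most
$O(\log(1/\epsilon))$ attempts and deadline $O(\log^9(1/\epsilon))$ such
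that, for every initial backlog,
\[
\ell(\pi)\le\epsilon,\qquad \nu(\pi)\le3 .
\]
The implied constants depend only on $\lambda$.
\end{theorem}
\begin{IEEEproof}
Apply Theorem~\ref{thm:policy} below with the least $k\ge k_0(\lambda)$
for which $10p^k\le\epsilon$.
\end{IEEEproof}

The order of the number of attempts cannot be improved. Under any policy
with a deadline, the numbers of first attempts in all sufficiently late
slots are independent Poisson variables with mean $\lambda$. A user with
at most $k$ attempts meets another user's first attempt every time with
probability at least $(1-e^{-\lambda})^k$.

\section{A Time Division Policy with Nested Offsets}

\subsection{Basic Structure of the Policy $\pi_k$}
Fix $\lambda\in(0,1/(2e))$ and a number $k$ of attempts. Set
\begin{equation}\label{eq:par}
\eta=\frac1k\Big(\frac1{2e}-\lambda\Big),\quad
N=\Big\lceil\frac{8k}{\eta^2}\Big\rceil,\quad r=7kN,\quad
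W=4kr,\quad B=NW,\quad D=4kB .
\end{equation}
For fixed $\lambda$, we have $N=O(k^3)$, $W=O(k^5)$ and $D=O(k^9)$.

Divide time into $W$ interleaved \emph{subsequences}, where subsequence
$c$ consists of the slots congruent to $c$ modulo $W$. We arrange them on
a circle, with $c+1$ to the right of $c$. A user does not know in which
subsequence it arrived. It can still move $d$ places along the circle, by
waiting for a number of slots congruent to $d$.

The offsets of a user from its subsequence of arrival are
\[
(d_0,d_1,d_2,d_3,d_4,\ldots)=(0,\,k,\,1,\,k-1,\,2,\ldots),
\]
that is, $d_{2i}=i$ and $d_{2i+1}=k-i$. They are nested: for
$0\le i<j\le k$,
\begin{equation}\label{eq:nested}
1\le d_i-d_j\le k\ \ \text{if $i$ is odd},\qquad
1\le d_j-d_i\le k\ \ \text{if $i$ is even}.
\end{equation}
The policy is given in Fig.~\ref{fig:policy}. Since $k<W\le B$, its waits
always satisfy
\begin{equation}\label{eq:wait}
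2B<t_j-t_{j-1}<4B .
\end{equation}
In particular, it has deadline $D$.

\begin{figure}[htbp]
\centering
\fbox{\parbox{5.8in}{
\centerline{\underline{\bf The Policy $\pi_k$}}
\medskip
Let $t_0$ be the slot of arrival. For $j=1,\ldots,k$, do the following.
\begin{enumerate}
\item Draw $U_j$ uniformly from $\{3N,\ldots,4N-1\}$.
\item Transmit in slot $t_j=t_{j-1}+U_jW+d_j-d_{j-1}$.
\item If the transmission succeeds, leave.
\end{enumerate}
If all $k$ attempts fail, drop the packet.}}
\caption{Time division with nested offsets. Only the differences
$t_j-t_{j-1}$ are needed to run the policy.}\label{fig:policy}
\end{figure}

To see the purpose of the nesting, consider a subsequence $c$ at either
end of a congested group. By~\eqref{eq:nested}, a user that makes its
$j$th attempt in $c$ has already failed at least $\lfloor(j-1)/2\rfloor$
times on \emph{each} side of $c$. One of these sides is uncongested, so
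the traffic offered to $c$ decays geometrically in $j$. Its total is then
bounded independently of $k$, whatever happens on the other side. The
congested group thus shrinks from both ends, and congestion can persist
only if it extends around the whole circle. We choose $W$ so large that
this is much rarer than the gap in the arrivals that starts a recovery.

\subsection{Reliability of the Policy}
\begin{theorem}\label{thm:policy}
For every $\lambda\in(0,1/(2e))$ there is a $k_0(\lambda)$ such that, for
all $k\ge k_0(\lambda)$ and every initial backlog,
$\ell(\pi_k)\le10p^k$ and $\nu(\pi_k)\le3$.
\end{theorem}
\begin{IEEEproof}
We regard the arrival of a user as a failed attempt number $0$, which
does not occupy the channel.

A \emph{run} is a set $I=\{x,x+W,\ldots,x+(N-1)W\}$ of $N$ consecutive
slots of one subsequence. Let $F_j(y)$ be the number of $j$th attempts
that fail in slot $y$, and put $f_j(I)=N^{-1}\sum_{y\in I}F_j(y)$. A user
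can make its $j$th attempt in slot $y$ only if its previous attempt
failed in the run
\[
R_j(y)=\{y-(d_j-d_{j-1})-uW:\ 3N\le u<4N\}.
\]
We call such a user a \emph{$j$-candidate} for $y$. Define
\[
g_j(y)=f_{j-1}(R_j(y)),\qquad \bar g_j(I)=\max_{y\in I}g_j(y)
\qquad(1\le j\le k),
\]
so that the number of $j$-candidates for $y$ is $Ng_j(y)$. Slot $y$ is
\emph{light} if $\sum_{j=1}^kg_j(y)\le1$, and \emph{heavy} otherwise.

A run $I$ is \emph{normal} if the following conditions hold, and
\emph{singular} otherwise.
\begin{itemize}
\item[(a)] $f_0(I)\le\lambda+\eta$.
\item[(b)] $f_j(I)\le\bar g_j(I)+\eta$ for every $1\le j\le k$ with
$\bar g_j(I)\le1$.
\item[(c)] If all slots of $I$ are light, then
$f_j(I)\le p\,\bar g_j(I)+\eta$ for every $1\le j\le k$.
\end{itemize}
Two runs are \emph{separated} if they lie in different subsequences, or
if their first slots are at least $2B$ apart. The first lemma shows that
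singular runs are rare, even during congestion.

\begin{lemma}\label{lem:singular}
Let $\delta=(2k+1)e^{-2k}$.
\begin{itemize}
\item[(i)] Let $I_1,\ldots,I_n$ be pairwise separated runs. Consider any
law of the arrivals under which the arrival counts in the slots of these
runs are independent, each being Poisson with mean $\lambda$ or
identically zero. Then all $n$ runs are singular with probability at most
$\delta^n$.
\item[(ii)] For every slot $y$ and $1\le j\le k$,
\[
\E F_j(y)\le p\,\E g_j(y)+\E[g_j(y)\ind\{y\text{ is heavy}\}].
\]
\end{itemize}
\end{lemma}
\emph{Proof:} See Appendix~B.

The next lemma is deterministic. It is where the nesting and the bound
$\lambda<1/(2e)$ are used.

\begin{lemma}\label{lem:side}
Let slot $y$ belong to subsequence $c$. Suppose that every run contained
in $(y-D,y)$ and in one of the subsequences $c-k,\ldots,c+k$ is normal.
Suppose also that all slots of $(y-D,y)$ in the subsequences
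$c+1,\ldots,c+k$ are light, or that this holds for $c-k,\ldots,c-1$. Then
$y$ is light.
\end{lemma}
\emph{Proof:} See Appendix~C.

Together, these lemmas show that the channel spends almost all of its
time uncongested.

\begin{lemma}\label{lem:light}
If $k$ is large enough in terms of $\lambda$, then
$\Pr\{y\text{ is heavy}\}\le4e^{-k}$ for all sufficiently large $y$.
\end{lemma}
\emph{Proof:} See Appendix~D.

Let $\phi_j=\limsup_{y\to\infty}\E F_j(y)$. Then $\phi_0=\lambda$ and
$\limsup_{y\to\infty}\E g_j(y)\le\phi_{j-1}$. The variable $Ng_j(y)$ is
at most the number of users whose attempt $j-1$ is scheduled in $R_j(y)$.
For large $y$, this number is Poisson with mean $\lambda N$. Hence
$\E g_j(y)^2\le\lambda^2+\lambda/N\le2\lambda^2$ when $k$ is large.
Lemma~\ref{lem:singular}(ii), Lemma~\ref{lem:light} and the
Cauchy--Schwarz inequality give
\[
\phi_j\le p\,\phi_{j-1}+3\lambda e^{-k/2}.
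\]
Since $3/(1-p)=3e<9$ and $e^{-1/2}<p$, it follows that
$\phi_j\le\lambda(p^j+9p^k)$ for $0\le j\le k$. Therefore
$\ell(\pi_k)=\phi_k/\lambda\le10p^k$.

A $j$-candidate for $y$ transmits in $y$ with probability $1/N$, so the
expected number of transmissions in $y$ is $\sum_j\E g_j(y)$. Thus
$\nu(\pi_k)\le\sum_{j=0}^{k-1}\phi_j/\lambda\le e+9kp^k$, which is at
most $3$ for large $k$.
\end{IEEEproof}

\section{Zero Throughput for the Class of Backoff Protocols}
\label{sec:backoff}
We now return to the protocols of Sec.~\ref{sec:classic}, which never
drop a packet. Call a slot \emph{open} if fewer than two users transmit
in it. Successes occur only in open slots.

\begin{theorem}\label{thm:backoff}
For every backoff protocol and every $\lambda>0$, the fraction of open
slots among the first $t$ tends to zero almost surely. In particular, the
throughput is zero, and the backlog at time $t$ is $\lambda t+o(t)$
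almost surely.
\end{theorem}
\begin{IEEEproof}
For $z\in[0,1]$, the \emph{$z$-system} starts empty and has each slot
jammed independently with probability $z$. All transmissions in a jammed
slot fail. Whether a slot is open still depends only on the number of
users that transmit. Let $\alpha_z(t)$ be the probability that slot $t$
is open in the $z$-system.

\begin{lemma}\label{lem:mono}
The probability $\alpha_z(t)$ is nonincreasing in $t$. Let $\alpha_z$ be
its limit. For every $\alpha>\alpha_z$ there is a $c>0$ such that, for
all large $T$, the probability that more than $\alpha T$ of the first $T$
slots are open is at most $e^{-cT}$. An initial backlog can only reduce
the set of open slots.
\end{lemma}
\emph{Proof:} See Appendix~E.

By this lemma and the Borel--Cantelli lemma, it suffices to prove that
$\alpha_0=0$.

Let $Z_0,Z_1,\ldots$ be independent geometric variables on
$\{1,2,\ldots\}$ with means $w_j=1/q_j$, and put $V_j=w_0+\cdots+w_j$.
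Attempt $j+1$ of a user is scheduled for slot number $Z_0+\cdots+Z_j$ of
its life. Let $H(t)$ be the expected number of attempts scheduled in the
first $t$ slots of its life. Then $H(1)>0$ and $H(t)\to\infty$. From an
empty start, the number of attempts scheduled for slot $t$ is Poisson
with mean $\lambda H(t)$. It is less than two with probability
\[
\beta(t)=(1+\lambda H(t))e^{-\lambda H(t)},
\]
and we have $\beta(t)<1$ and $\beta(t)\to0$. Let $\psi(T)$ be the
probability that each of the first $T$ slots has at least two scheduled
attempts. On that event nobody succeeds in these slots. The users with a
given arrival slot and a given schedule up to slot $T$ form independent
Poisson counts, so Harris's inequality gives
\begin{equation}\label{eq:psi}
\psi(T)\ge\prod_{t=1}^T(1-\beta(t))=e^{-o(T)} .
\end{equation}

\emph{Case 1: $w_j/V_j\to0$.} This case is covered by~\cite{KM}, and we
include the short argument. Here $V_{j-1}/V_j\to1$, so $\log V_j=o(j)$.
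Markov's inequality gives $H(t)\ge(j+1)/2$ for $t\ge2V_j$. Hence
$H(t)/\log t\to\infty$, the series $\sum_t\beta(t)$ converges, and
$\inf_T\psi(T)>0$. Let $A_s$ be the event that the users arriving from
slot $s$ onward schedule at least two attempts in every slot $t\ge s$.
These events have positive probability and form a stationary ergodic
sequence, being shifts of a function of an i.i.d.\ sequence. Almost
surely one of them occurs, and then only finitely many slots are open.
Thus $\alpha_0=0$.

\emph{Case 2: for some $\kappa>0$, we have $w_j\ge\kappa V_j$ for
infinitely many $j$.} We show that the users waiting in one such state
can replace a fixed part of the jamming. Put
\[
\theta=\lambda\kappa/80,\qquad
b=1-\exp\big(-\lambda e^{-10/\kappa}/32\big).
\]

\begin{lemma}\label{lem:descent}
Let $z\in[0,1]$ and $z'=1-(1-z)(1-b)$. If $\alpha_{z'}<\theta$, then
$\alpha_z\le\alpha_{z'}$.
\end{lemma}
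\emph{Proof:} See Appendix~F.

If the first $t$ slots are all jammed, every attempt scheduled for slot
$t$ is made. Hence $\alpha_z\le\alpha_z(t)\le\beta(t)+1-z^t$ for every
$t$, and so $\alpha_z\to0$ as $z\to1$. Let $z_n=1-(1-b)^n$. For all large
$n$ we have $\alpha_{z_n}<\theta$, and $n$ applications of
Lemma~\ref{lem:descent} give
\[
\alpha_0\le\alpha_{z_1}\le\cdots\le\alpha_{z_n}.
\]
Letting $n\to\infty$ yields $\alpha_0=0$.
\end{IEEEproof}

\section{Conclusion}
Acknowledgements alone support random access at every rate below
$1/(2e)$ with arbitrarily small loss. The policy that achieves this uses
time division with private, nested offsets in place of a common clock.
Backoff protocols that insist on delivering every packet have throughput
zero. Two questions remain: what the largest reliably achievable rate is,
and whether some policy outside the backoff class has positive throughput
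without ever dropping a packet.

\section*{Appendix A. Standard Inequalities}
\begin{itemize}
\item[I1] (Bounded differences~\cite{McD}.) Let $X$ be a function of at
most $n$ independent variables that changes by at most $h$ when one
variable changes. Then $\Pr\{X\ge\E X+u\}\le\exp(-2u^2/(nh^2))$ for
$u>0$. The same bound holds for the lower tail.
\item[I2] (Poisson tails.) If $X$ is Poisson with mean $\mu$, then
$\Pr\{X\ge\mu+u\}\le\exp(-u^2/(2\mu+2u))$ for $u>0$, and
$\Pr\{X\le\mu/2\}\le e^{-\mu/8}$.
\item[I3] (Harris~\cite{Harris}.) If $A_1,\ldots,A_n$ are increasing
events in finitely many independent real variables, then
$\Pr\{\bigcap_iA_i\}\ge\prod_i\Pr\{A_i\}$.
\end{itemize}

\section*{Appendix B. Proof of Lemma~\ref{lem:singular}}
Fix all arrivals, and write $U_{v,j}$ for the variable $U_j$ of user $v$.
Only finitely many of these independent uniform variables are relevant.
Let $I$ be a run with first slot $x$, so that $I\subset[x,x+B)$. Let $K$
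be the set of pairs $(v,j)$ such that $v$ is a $j$-candidate for some
slot of $I$.

By~\eqref{eq:wait}, the set $K$ is determined by the arrivals and
failures before slot $x-B$. For $(v,j)\in K$, the possible slots of
attempt $j$ form a run that meets $I$. They lie in the subsequence of $I$
and after slot $x-B$. Now alter the variables $(U_{v,j})_{(v,j)\in K}$
arbitrarily. This has two consequences.
\begin{enumerate}
\item No transmission in a slot up to $x-B$ changes. Hence $K$, and the
values $g_j(y)$ for $y\in I$, do not change.
\item No transmission before slot $x+B$ changes outside the subsequence
of $I$. Indeed, such a transmission follows an arrival or failure before
slot $x-B$, and its variable is not indexed by $K$.
\end{enumerate}
By the first fact, the sample space is partitioned into classes, each
specified by $K$ and by the values of the variables outside $K$. Within a
class, the variables indexed by $K$ are independent and uniform. We
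condition on a class.

A run that meets $I$ contains the first or the last slot of $I$. So every
candidate for a slot of $I$ is a candidate for one of these two slots.

If $\bar g_j(I)\le1$, there are therefore at most $2N$ pairs $(v,j)$ in
$K$ with this $j$. The number of $j$th attempts in $I$ is a sum of at
most $2N$ independent indicators, and has mean
$\sum_{y\in I}g_j(y)\le N\bar g_j(I)$. By I1, condition (b) fails for
this $j$ with probability at most $e^{-\eta^2N}$.

A light slot has at most $N$ candidates. A candidate that transmits there
succeeds with probability at least $(1-1/N)^{N-1}\ge1/e$. The conditional
mean of $F_j(y)$ is thus at most $pg_j(y)$ if $y$ is light, and at most
$g_j(y)$ in any case. This proves (ii).

If all slots of $I$ are light, then $|K|\le2N$, and $Nf_j(I)$ has
conditional mean at most $Np\,\bar g_j(I)$. Removing one transmission
lowers this count by at most $2$, and adding one raises it by at most
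$2$. Changing one variable thus changes it by at most $2$. By I1,
condition (c) fails for a given $j$ with probability at most
$e^{-\eta^2N/4}\le e^{-2k}$.

In every class, the probability that $I$ is singular is therefore at most
\[
\xi(I)=\ind\{f_0(I)>\lambda+\eta\}+2ke^{-2k}.
\]
Order $I_1,\ldots,I_n$ by their first slots and take $I=I_n$. For $i<n$,
the status of $I_i$ depends on the arrivals, on failures before slot
$x-B$, and on the transmissions in $I_i$. By separation, either $I_i$
ends before $x-B$, or it lies in another subsequence and ends before
$x+B$. Its status is thus constant on each class. By induction on $n$,
\[
\Pr\{I_1,\ldots,I_n\text{ are singular}\mid\text{arrivals}\}
\le\prod_{i=1}^n\xi(I_i).
\]
The runs are disjoint, so the factors are independent. Since
$\lambda+\eta<1$, I2 gives
$\Pr\{f_0(I_i)>\lambda+\eta\}\le e^{-\eta^2N/2}\le e^{-2k}$. Hence
$\E\xi(I_i)\le\delta$, which proves (i).

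\section*{Appendix C. Proof of Lemma~\ref{lem:side}}
Fix $1\le j\le k$. We trace backward the slots through which a
$j$-candidate for $y$ can pass. Put
\[
Y_j=\{y\},\qquad Y_{i-1}=\bigcup_{x\in Y_i}R_i(x)\quad(i=j,\ldots,1).
\]
For $0\le i<j$, the set $Y_i$ lies in subsequence $c+d_i-d_j$, and
by~\eqref{eq:wait} it lies in $(y-D,y)$. All runs in these unions are
therefore normal.

By~\eqref{eq:nested}, all slots of $Y_i$ are light for every odd $i<j$ if
the right side of $c$ is the light one, and for every even $i<j$ if the
left side is. Fix a light side. Put $p_i=p$ for the indices of the
corresponding parity, and $p_i=1$ for the others.

Let $a_i=\max_{x\in Y_i}g_i(x)$ for $1\le i\le j$. Condition (a) gives
$a_1\le\lambda+\eta$. For $x\in Y_{i+1}$ we have
$g_{i+1}(x)=f_i(R_{i+1}(x))$ and $R_{i+1}(x)\subset Y_i$. Conditions (b)
and (c) give
\[
a_{i+1}\le p_ia_i+\eta\qquad(1\le i<j).
\]
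Here (b) applies because, inductively, $a_i\le\lambda+i\eta\le1/(2e)$.

A product of $l$ consecutive factors $p_i$ is at most
$p^{\lfloor l/2\rfloor}$, and
$\sum_{l\ge0}p^{\lfloor l/2\rfloor}=2/(1-p)=2e$. Hence
\[
g_j(y)=a_j\le\lambda p^{\lfloor(j-1)/2\rfloor}+2e\eta .
\]
Summing over $j$ and using~\eqref{eq:par}, we obtain
$\sum_{j=1}^kg_j(y)\le2e(\lambda+k\eta)=1$.

\section*{Appendix D. Proof of Lemma~\ref{lem:light}}
An \emph{arc} is a set of consecutive subsequences on the circle. It is
\emph{clear at time $t$} if all its slots in $(t-D,t]$ are light.

\emph{Step 1: clear arcs persist and grow.} Suppose that an arc of at
least $2k$ subsequences is clear at time $t$, and let $t'\ge t$.
\begin{itemize}
\item[(P)] If all runs in $(t-D,t']$ that lie in the arc or within
distance $k$ of it are normal, then the arc is clear at all times in
$[t,t']$.
\item[(G)] If all runs in $(t-D,t']$ are normal and $t'\ge t+WD$, then
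the whole circle is clear at time $t'$.
\end{itemize}
Each member of the arc has its $k$ nearest neighbors on at least one side
inside the arc. So (P) follows from Lemma~\ref{lem:side} by induction on
the slots. For (G), the same lemma shows that all slots in $(t,t']$ of a
subsequence adjacent to the arc are light. The arc enlarged by this
subsequence is then clear at time $t+D$. Repeating this at most $W$ times
and applying (P) proves (G).

\emph{Step 2: stages and epochs.} Let $L=(W+1)D$. Since $L$ is bounded by
a polynomial in $k$, for large $k$ we have
\begin{equation}\label{eq:Ldelta}
4L\delta\le e^{-k}.
\end{equation}
Let $M=\lceil ke^{6k^2N}\rceil$ and $y\ge2rL(M+1)$. Divide the
$2rL(M+1)$ slots ending at $y$ into \emph{epochs} $1,\ldots,M+1$, each
consisting of $2r$ \emph{stages} of $L$ slots. All these slots are
positive. A stage is normal if all runs contained in it are normal.
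Divide the circle into $r$ \emph{sectors}, each an arc of $4k$
subsequences. The \emph{core} of a sector consists of its middle $2k$
subsequences.

Call epoch $n\ge2$ \emph{good} if it has a normal stage, and some sector
has no singular run within epochs $n-1$ and $n$. We claim:
\begin{itemize}
\item[(R)] If the circle is clear at the end of some stage of epoch
$n-1$, and epoch $n$ is good, then the circle is clear at the end of
every normal stage of epoch $n$.
\end{itemize}
By (P), the core of the sector without singular runs stays clear until
the end of epoch $n$. If $(s,s+L]$ is a normal stage of that epoch, apply
(G) with $t=s+D$ and $t'=s+L$. This proves (R).

If an epoch is not good, there is a singular run in each of its $r$
odd-numbered stages, or one in each sector within the two epochs. In
either case these $r$ runs are pairwise separated. A run is determined by
its first slot, so there are at most $L^r$ choices in the first case and
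$(4L)^r$ in the second. By Lemma~\ref{lem:singular}(i)
and~\eqref{eq:Ldelta}, the probability that one of the epochs
$2,\ldots,M+1$ is not good is at most
\begin{equation}\label{eq:good}
2M(4L\delta)^r\le2Me^{-7k^2N}\le4ke^{-k^2N}\le e^{-k}.
\end{equation}

\emph{Step 3: recovery from an arbitrary state.} Call an epoch
\emph{seeded} if no user arrives in the first sector during the first
$2D$ slots of the epoch. This concerns $4k\cdot2D/W=32k^2N$ slots. Since
$32\lambda<6$, the epochs are seeded independently with probability at
least $e^{-6k^2N}$. The probability that none of the first $M$ is seeded
is at most $e^{-k}$.

Condition on the first seeded epoch being epoch $n\le M$, and let it
begin with slot $s+1$. The arrival counts after slot $s$ are then
independent, and each is Poisson with mean $\lambda$ or zero. By
Lemma~\ref{lem:singular}(i), all runs in $(s,s+2L]$ are normal except
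with probability at most $2L\delta\le e^{-k}$.

A candidate for a slot arrived fewer than $D$ slots earlier, in a
subsequence at distance at most $k$. Hence the slots of the first core in
$(s+D,s+2D]$ have no candidates, and this core is clear at time $s+2D$.
If all runs in $(s,s+2L]$ are normal, (G) shows that the circle is clear
at time $s+2L$, the end of the second stage of epoch $n$.

\emph{Step 4: conclusion.} The last stage of epoch $M+1$ is normal except
with probability at most $L\delta\le e^{-k}$. We add this probability
to~\eqref{eq:good} and to the two exceptional probabilities in Step~3.
Outside an event of probability $4e^{-k}$, Step~3 and repeated use of (R)
show that the circle is clear at time $y$. In particular, $y$ is light.

\section*{Appendix E. Proof of Lemma~\ref{lem:mono}}
We use the following comparison. Consider two systems such that every
user of the first is also a user of the second, with the same arrival
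slot and schedule. Suppose that each slot jammed in the first is, in the
second, either jammed or used by one of the additional users. Then
\begin{equation}\label{eq:compare}
\text{every transmission made in the first system is made in the second.}
\end{equation}
This follows by induction on the slots: an attempt that fails in the
first system also fails in the second, so every user present in the first
is present in the second. In particular, a slot that is open in the
second system is open in the first. This proves the statement about an
initial backlog.

Deleting the users that arrive in slot $1$ leaves a copy of the
$z$-system delayed by one slot. Hence $\alpha_z(t+1)\le\alpha_z(t)$.

Given $\alpha>\alpha_z$, choose $h$ with
$h^{-1}\sum_{t\le h}\alpha_z(t)<\alpha$. Cut time into intervals of $h$
slots, and in each run a separate system with only the users that arrive
there. By~\eqref{eq:compare}, the number of open slots among the first
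$T$ is at most a sum of $\lceil T/h\rceil$ independent variables, each in
$[0,h]$ and with mean $\sum_{t\le h}\alpha_z(t)$. The exponential bound
follows from I1.

\section*{Appendix F. Proof of Lemma~\ref{lem:descent}}
Fix $\alpha\in(\alpha_{z'},\theta)$. Take a large $j$ with
$w_j\ge\kappa V_j$, and let $T=2\lceil2V_j\rceil$. Since $V_j\ge j+1$, we
may assume that
\begin{equation}\label{eq:T}
4V_j\le T\le5V_j\le5w_j/\kappa,\qquad q_j\le1/2 .
\end{equation}
Below, $c_1$ and $c_2$ are positive constants that do not depend on $j$.
Cut the time of the $z$-system into blocks of $T$ slots. The system is
\emph{full} at the boundary of a block if at least $\lambda w_j/16$ users
are in state $j$. We consider one block, conditional on the past, and
call the users that arrive during it \emph{new}.

\emph{Step 1: the supply of users to state $j$.} Let $X$ be the number of
new users that would be in state $j$ at the end of the block if all their
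attempts failed. Put $\tau=Z_0+\cdots+Z_{j-1}$. Then $X$ is Poisson with
mean
\[
\lambda\sum_{t=1}^T\Pr\{\tau\le t<\tau+Z_j\}
\ge\lambda\Pr\{\tau\le T/2\}\,\E\min(Z_j,T/2)\ge\frac{\lambda w_j}{4}.
\]
The last inequality uses Markov's inequality and
$\E\min(Z_j,T/2)=w_j(1-(1-q_j)^{T/2})\ge w_j/2$. By I2 and~\eqref{eq:T},
\begin{equation}\label{eq:X}
\Pr\{X<\lambda w_j/8\}\le e^{-c_1T}.
\end{equation}
At the end of the block, the number of users in state $j$ is at least $X$
minus the number of successes in the block.

\emph{Step 2: the system can become full from any state.} With
probability $\psi(T)$, the new users schedule at least two attempts in
every slot of the block, and then nobody succeeds. By~\eqref{eq:psi}
and~\eqref{eq:X}, the system is full at the end of the block with
probability at least
\[
\rho=\psi(T)-e^{-c_1T}=e^{-o(T)} .
\]

\emph{Step 3: a full system stays full.} Suppose that the system is full
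at the start of the block. List $m=\lceil\lambda w_j/16\rceil$ of its
users in state $j$. Each of them, independently, stays silent throughout
the block with probability
\[
(1-q_j)^T\ge e^{-2q_jT}\ge e^{-10/\kappa}.
\]
Let $m'=\lceil me^{-10/\kappa}/2\rceil$, and let $S$ be the event that at
least $m'$ of them stay silent. By I1 and~\eqref{eq:T}, the probability
that $S$ fails is exponentially small in $T$, at a rate that does not
depend on $j$.

In each slot, watch the first $m'$ listed users that have not yet
transmitted in the block. If fewer remain, make up the number with
fictitious users that also transmit with probability $q_j$. Mark the slot
if a watched user transmits. The slots are marked independently, each
with probability
\[
1-(1-q_j)^{m'}\ge1-e^{-q_jm'}\ge b .
\]
The marks are also independent of the jamming and of the arrivals and
schedules of the new users, since a listed user is watched only up to its
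first transmission. Erase marks independently so that their probability
is exactly $b$.

Run an auxiliary system that contains only the new users, and in which a
slot is jammed if it is marked or is jammed in the $z$-system. This is a
$z'$-system. On $S$, every mark is a real transmission by a listed user.
By~\eqref{eq:compare}, every open slot of the block in the $z$-system is
then open in the auxiliary system. We apply Lemma~\ref{lem:mono} to the
latter. Its constant depends on the protocol, $\lambda$, $z'$ and
$\alpha$, but not on $j$. Together with~\eqref{eq:X}, this shows that
with probability at least $1-e^{-c_2T}$ the block has at most $\alpha T$
open slots and $X\ge\lambda w_j/8$. In that case the number of successes
is at most $\theta T\le\lambda w_j/16$, so the system is full at the end
of the block.

\emph{Step 4: conclusion.} Let $u_n$ be the probability that the system
is not full after $n$ blocks. Steps~2 and~3 give
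$u_{n+1}\le(1-\rho)u_n+e^{-c_2T}$, and so
$\limsup_nu_n\le e^{-c_2T}/\rho$. By Step~3, the expected fraction of
open slots in block $n+1$ is at most $\alpha+e^{-c_2T}+u_n$. By
Lemma~\ref{lem:mono}, it is at least $\alpha_z$. Hence
\[
\alpha_z\le\alpha+e^{-c_2T}+e^{-c_2T}/\rho .
\]
Let $j\to\infty$ along the indices with $w_j\ge\kappa V_j$. Then
$T\to\infty$, and the last two terms vanish because $\rho=e^{-o(T)}$.
Letting $\alpha\downarrow\alpha_{z'}$ completes the proof.

\end{document}
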